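\documentclass[a4paper,11pt]{amsart}
\usepackage[text={400pt,660pt},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\numberwithin{equation}{section}

\renewcommand{\L}{\mathcal L}
\renewcommand{\r}{\mathbf r}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\Q}{\mathsf Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\DD}{\mathbf D}
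\newcommand{\BB}{\mathbf B}
\newcommand{\La}{\Lambda}
\newcommand{\be}{\bar\eta}
\newcommand{\ep}{\varepsilon}
\newcommand{\deff}{d_{\mathrm{eff}}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{Cov}

\title[Additive functionals of lattice gases]{Scaling limit of additive functionals for lattice gases: Gibbs measures and non-reversible dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gu, Yang and Zhao found the scaling limit of $\int_0^t f(\eta_s)\d s$, for every centered local function $f$, when $(\eta_t)_{t\geq0}$ is a speed-change exclusion process reversible for a Bernoulli measure. We remove both the product structure and the reversibility. Our theorem holds in every dimension and for every degree, including the two critical cases. The invariant measure is a Gibbs measure that is strongly mixing at the given chemical potential, and the rates satisfy a local balance condition. This covers the Kawasaki dynamics of the planar Ising model off the transition line. It also covers every irreducible finite-range exclusion process with Bernoulli invariant measure and zero mean current, in particular the mean-zero asymmetric exclusion process. The main tool is a scale-invariant representation of local functions as divergences.
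\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(\eta_t)_{t\geq0}$ be a stationary particle system on $\Zd$ that conserves the number of particles, and let $f$ be a centered local function. The size of the additive functional
\[
\Gamma_t(f):=\int_0^t f(\eta_s)\d s
\]
reflects the slow relaxation of the density. If $f$ has a finite $H^{-1}$ norm, the fluctuations are Brownian and of order $\sqrt t$. This is due to Kipnis and Varadhan \cite{KV} for reversible dynamics, and to Varadhan \cite{V95} under a sector condition.

For general $f$, the answer depends on the effective dimension $\deff:=d\times\deg(f)$, where $\deg(f)$ is the order to which the mean of $f$ vanishes as a function of the density. The work on solvable and gradient models \cite{K,SX,S,QJS} leads to the normalization
\[
a(N,1):=N^{3/4},\qquad a(N,2):=\sqrt{N\log N},\qquad a(N,k):=\sqrt N\quad(3\leq k\leq\infty).
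\]
For non-gradient exclusion processes reversible for a Bernoulli measure, Gon\c calves and Jara \cite{GJ} treated $\deff=1$. Gu, Yang and Zhao \cite{GYZ} then completed the picture by solving the critical cases $\deff=2$. Their proof uses the product structure, through the chaos expansion and a comparison with a self-dual process. It also uses the quantitative homogenization theory of \cite{FGW,GY}, which is developed for reversible dynamics. We show that neither assumption is needed.

\begin{theorem}[Informal statement]
For a locally balanced lattice gas, reversible or not, with a strongly mixing Gibbs invariant measure, and for every centered local function $f\neq0$, the process $(\Gamma_{Nt}(f)/a(N,\deff))_{t\geq0}$ converges to a non-degenerate Gaussian process.
\end{theorem}

\subsection{Main result}
The configurations are the elements $\eta$ of $\{0,1\}^{\Zd}$. We write $\eta^{x,y}$ for $\eta$ with the values at $x$ and $y$ exchanged, and $\pi_{x,y}F(\eta):=F(\eta^{x,y})-F(\eta)$. Translations act by $\tau_xF(\eta):=F(\eta(x+\cdot))$.

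Let $\mu$ be a Gibbs measure for a translation-invariant potential of finite range, in which the chemical potential is included. Its specification in a volume $V$ with boundary condition $\xi$ is $\mu_V^\xi$. We use the mixing condition of Martinelli and Olivieri \cite{MO}.

\begin{hypothesis}\label{hyp.mu}
There are $\ell_0\in\mathbb N$ and $C,c>0$ with the following property. Let $V$ be a finite union of grid cubes $\ell_0x+[0,\ell_0)^d$, $x\in\Zd$, and let $F,G$ depend only on the sites of $A,B\subset V$ respectively. Then, for every $\xi$,
\begin{equation}\label{eq.SM}
|\cov_{\mu_V^\xi}(F,G)|\leq C|A||B|\,\|F\|_\infty\|G\|_\infty\, e^{-c\dist(A,B)}.
\end{equation}
\end{hypothesis}

Nothing is assumed at other values of the chemical potential. Under \eqref{eq.SM} the Gibbs measure is unique, hence translation invariant. We write $\E$ for the expectation under $\mu$, and also for the process started from $\mu$. The generator is
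\[
\L:=\sum_{\{x,y\}}c_{x,y}\pi_{x,y}.
\]

\begin{hypothesis}\label{hyp.c}
The rates satisfy the following conditions.
\begin{enumerate}
\item Local and homogeneous: $c_{x,y}=c_{y,x}=\tau_xc_{0,y-x}\geq0$ are local functions, and they vanish when $|x-y|$ is large.
\item Irreducible: for all $z$ in some set generating the group $\Zd$, we have $c_{0,z}(\eta)+c_{0,z}(\eta^{0,z})>0$ whenever $\eta(0)\neq\eta(z)$.
\item Local balance: there is a finite sum $\L_0=\sum_{\{y,z\}}\tilde c_{y,z}\pi_{y,z}$, with local coefficients of any sign, such that $c_{y,z}=\sum_x\tau_x\tilde c_{y-x,z-x}$ and $\E[\L_0u]=0$ for every local $u$.
\end{enumerate}
\end{hypothesis}

Thus $\L=\sum_x\L_x$ with $\L_x:=\tau_x\L_0\tau_{-x}$, and $\mu$ is invariant. Detailed balance implies (3), with $\L_0=\frac12\sum_zc_{0,z}\pi_{0,z}$. So does any decomposition of the dynamics into local cycles. See \cite{DG} for non-reversible examples with Gibbs measures.

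For a local function $f$, we define its \emph{masses} through joint cumulants:
\[
\m_0(f):=\E[f],\qquad \m_k(f):=\sum_{x_1,\dots,x_k}\br{f;\eta(x_1);\dots;\eta(x_k)}.
\]
They are the derivatives of the mean of $f$ in the chemical potential. The compressibility is $\chi:=\m_1(\eta(0))>0$. We set
\[
p=\deg(f):=\inf\{k:\m_k(f)\neq0\},\qquad \kappa:=\frac{\m_p(f)}{p!\,\chi^p}\quad(p<\infty).
\]
For a Bernoulli measure this is the degree used in \cite{GYZ}, and $\kappa=\bar f^{(p)}(\rho)/p!$, where $\bar f(\rho)$ is the mean of $f$ at density $\rho$. The diffusion matrix $\DD$ is constructed in Section~\ref{subsec.D}. It is symmetric and positive definite. For reversible dynamics it is given by the usual formula
\begin{equation}\label{eq.var}
\chi\,\xi\cdot\DD\xi=\inf_{\phi\text{ local}}\frac14\sum_z\E\Big[c_{0,z}\Big(\pi_{0,z}\sum_x\big((\xi\cdot x)\eta(x)+\tau_x\phi\big)\Big)^2\Big].
\end{equation}

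\begin{theorem}\label{thm.main}
Assume Hypotheses~\ref{hyp.mu} and~\ref{hyp.c}, and start the process from $\mu$. For every centered local function $f\neq0$, the process $(\Gamma_{Nt}(f)/a(N,\deff))_{t\geq0}$ converges weakly in $C(\R_+,\R)$ as $N\to\infty$. The limit is as follows.
\begin{itemize}
\item For $d=1$ and $p=1$, it is the fractional Brownian motion with covariance
\[
\frac{2\chi\kappa^2}{3\sqrt{\pi\DD}}\big(t^{3/2}+s^{3/2}-|t-s|^{3/2}\big).
\]
\item For $d=2$ and $p=1$, it is a Brownian motion of variance $\dfrac{\chi\kappa^2}{2\pi\sqrt{\det\DD}}$.
\item For $d=1$ and $p=2$, it is a Brownian motion of variance $\dfrac{\chi^2\kappa^2}{\pi\DD}$.
\item For $\deff>2$, it is a Brownian motion of variance $\sigma^2(f)\in(0,\infty)$. In the reversible case, $\sigma^2(f)=2\sup_{g\text{ local}}\E[2fg+g\L g]$.
\end{itemize}
\end{theorem}

The two main theorems of \cite{GYZ} are the special case of a Bernoulli measure with reversible nearest-neighbor rates. Here are three families of new cases.

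\begin{corollary}\label{cor.main}
Under (1) and (2) of Hypothesis~\ref{hyp.c}, the conclusion of Theorem~\ref{thm.main} holds in each of the following situations.
\begin{enumerate}
\item[(a)] $d=1$, and the dynamics is reversible for the Gibbs measure of an arbitrary translation-invariant finite-range potential.
\item[(b)] $d=2$, and the dynamics is reversible for the nearest-neighbor ferromagnetic Ising model with $\beta<\beta_c$ or $h\neq0$.
\item[(c)] $d\geq1$, the measure $\mu$ is an invariant Bernoulli measure of density in $(0,1)$, and the mean current
\[
\mathbf j(\rho):=\tfrac12\sum_zz\,\E_\rho\big[c_{0,z}(\eta(0)-\eta(z))\big]
\]
vanishes under the Bernoulli measure of every density $\rho$.
\end{enumerate}
\end{corollary}

Indeed, Hypothesis~\ref{hyp.mu} is classical in case (a), and it is proved in \cite{MOS,SSh} in case (b). In case (c), local balance is verified in Appendix~\ref{app}. This case contains the irreducible finite-range exclusion processes whose jump law has mean zero.

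The condition on the current cannot simply be dropped. For exclusion with a drift and $\rho\neq\frac12$, the occupation time is diffusive even for $d\leq2$; see \cite{SeS,B}. We prove nothing about driven systems, nor about the Ising model with $h=0$ and $\beta\geq\beta_c$.

\subsection{Related literature}
For mean-zero exclusion, the diffusive regime and the orders of the variance are studied in \cite{V95,S}. The case $\deff=1$ is proved in \cite{GJ}. The account in \cite[Section~1.5]{BGS} leaves the remaining non-diffusive limits open. For mean-zero exclusion these are the two critical cases, and Corollary~\ref{cor.main}(c) settles both. We are not aware of an earlier limit theorem in the critical cases for a lattice gas with a non-product invariant measure.

The non-gradient method is due to Varadhan \cite{V93}. It was extended to mean-zero exclusion by Xu \cite{X}, using cycle decompositions. Varadhan and Yau \cite{VY} extended it to Gibbs measures that are mixing uniformly in the chemical potential. In these works, as in \cite{BS}, closed forms are characterized through a spectral gap for the conservative dynamics. We follow Varadhan's averaging construction, but replace that gap by Proposition~\ref{prop.flow}. This proposition is related in spirit to the Nash inequalities of \cite{BZ} and to the multiscale argument of \cite{GJ}.

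\subsection{Outline of the proof}
The basic estimate says that a function $F$ of degree at least $m$, supported in a box of size $R$, is a divergence up to an error of order $K^{-md/2}\|F\|$ supported in a box of size $KR$. To prove it, we use the Poincar\'e inequality of the Glauber dynamics to express $F$ through the creation of particles. We then move each created particle to a distant annulus, which costs only a divergence. This lowers the degree by one and gains a factor $K^{-d/2}$. The estimate yields both the $H^{-1}$ bounds and the correctors.

In the critical cases we use the martingale method of \cite{K,QJS}. The martingale is attached to a two-scale expansion, an idea that we take from \cite{GYZ}. Our expansion differs in two ways. First, the corrector is a fixed local function of accuracy $\ep$. It produces an error $\ep\sqrt{N\log N}$, so no rate of homogenization is needed. Second, both critical cases are built on the Green function of $\R^2$, so no solvable particle system is needed.

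\subsection{Organization of the paper}
Section~\ref{sec.pre} collects the static estimates. Section~\ref{sec.KV} proves the basic estimate and treats $\deff>2$. The correctors are built in Section~\ref{sec.cor}. Sections~\ref{sec.crit} and~\ref{sec.fbm} treat $\deff=2$ and $\deff=1$.

\section{Preliminaries}\label{sec.pre}

\subsection{Notation}
We write $\br{F,G}:=\E[FG]$, $\|F\|:=\br{F,F}^{1/2}$ and $\be(x):=\eta(x)-\E[\eta(0)]$. A bond $b$ is a pair of nearest neighbors. The range of the potential is $\r$. Let
\[
\La_R:=[-R\ell_0,R\ell_0)^d\cap\Zd,\qquad \cN_R:=\sum_{x\in\La_R}\eta(x)\qquad(R\in\mathbb N).
\]
The functions of the sites in $\La_R$ form the space $\F_R$, and $\E_R$ is the conditional expectation onto $\F_R$. Replacing $\ell_0$ by a multiple, we assume that $\ell_0>\r+2$, that $\L_0$ exchanges only sites of $\La_1$, and that $c_{0,z}=0$ for $z\notin\La_1$.

There is $\delta>0$ such that each value of a spin has probability at least $2\delta$ given all the other spins. We call this \emph{finite energy}. It implies that changing a bounded number of spins changes probabilities by a bounded factor. Hence $\pi_{x,y}$ is bounded on every $L^k$. Moreover, $\pi_b$ commutes with the conditional expectation given any set of sites that contains the $\r$-neighborhood of $b$.

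We use the operator
\[
D_xg(\eta):=(1-\eta(x))\big(g(\eta+\delta_x)-g(\eta)\big),
\]
where $\eta+\delta_x$ has an additional particle at $x$.

\subsection{Consequences of mixing}

\begin{lemma}\label{lem.mix}
The following estimates hold.
\begin{enumerate}
\item Let $V$ be a finite union of grid cubes, or the complement of some $\La_R$. Then \eqref{eq.SM} holds in $V$. If $F$ depends on the sites of $A$, flipping $\xi(y)$ changes $\mu_V^\xi(F)$ by at most $C|A|\|F\|_\infty e^{-c\dist(y,A)}$.
\item For $F\in\F_R$ and $S\geq2R$, we have $|\mu^\xi_{\La_S}(F)-\E F|\leq Ce^{-cS}\E|F|$. In particular, $\|FG\|\leq C\|F\|\|G\|$ if $G$ depends only on the sites outside $\La_{2R}$.
\item The variance of $g$ under $\mu^\xi_{\La_R}$ is at most $C\sum_{x\in\La_R}\mu_{\La_R}^\xi((D_xg)^2)$.
\item For fixed centered local functions $F,G$,
\begin{gather*}
\Big\|\sum_xa(x)\tau_xF\Big\|_{L^4}\leq C\|a\|_{\ell^2},\\
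\Big\|\sum_{x,y}a(x,y)\big(\tau_xF\,\tau_yG-\br{\tau_xF,\tau_yG}\big)\Big\|_{L^4}\leq C\|a\|_{\ell^2}.
\end{gather*}
\item For $F\in\F_R$, we have $|\m_k(F)|\leq C_kR^{kd}\|F\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Flipping $\xi(y)$ tilts $\mu_V^\xi$ by a function $h_y$ of the sites near $y$, bounded above and below. So \eqref{eq.SM} gives (1) for finite $V$. The case of $\La_R^c$ follows by letting $M\to\infty$ in $\La_M\setminus\La_R$.

For (2), the flip multiplies the probability of a configuration $\sigma$ of $\La_R$ by $\mu^{\xi\sigma}_{\La_S\setminus\La_R}(h_y)/\mu^\xi_{\La_S}(h_y)$. By (1), this ratio is $1+O(e^{-cS})$. It remains to flip the boundary spins one at a time.

Item (3) is the uniform spectral gap of the Glauber dynamics under strong mixing \cite{MO,M}.

For (4), the joint cumulants of translates of fixed local functions decay exponentially in the diameter, by \eqref{eq.SM}. Expand the fourth moment in cumulants and fix the relative positions inside each cumulant. Because of the centering, each remaining variable occurs in at least two of the four factors $a$. Repeated use of the Cauchy--Schwarz inequality bounds the sum by $\|a\|_{\ell^2}^4$.

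For (5), every cumulant is at most $C\|F\|$. If $t=\max_i|x_i|\geq C_kR$, some annulus $\La_{2S}\setminus\La_S$ with $S\geq\max(R,c_kt)$ contains no $x_i$ and separates one of them from $\La_R$. By (2), the cumulant is then at most $Ce^{-cS}\|F\|$.
\end{proof}

The masses are translation invariant, and
\begin{equation}\label{eq.tilt}
\m_k(F)=\lim_{M\to\infty}\partial_\lambda^k\big|_{\lambda=0}\frac{\E[Fe^{\lambda\cN_M}]}{\E[e^{\lambda\cN_M}]}.
\end{equation}
Conditioning on the complement of a sparse sublattice shows that the variance of $\cN_M$ is at least $cM^d$, so $\chi>0$. From \eqref{eq.tilt} and the decay of cumulants,
\begin{equation}\label{eq.m2}
\m_k(\be(x)\be(y))=2\chi^2\,\mathbf 1_{\{k=2\}}+O(e^{-c|x-y|}),\qquad k=0,1,2.
\end{equation}
Hence $\m_0,\m_1,\m_2$ are linearly independent. We fix local functions $h_0,h_1,h_2$ with $\m_k(h_j)=\mathbf 1_{\{j=k\}}$ for $j,k\leq2$.

The next statement is the moving particle lemma; see \cite{SY,Q}. We include a short proof.

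\begin{lemma}\label{lem.move}
For every $g\in L^2$ and $S\geq1$,
\[
\sum_{x,y\in\La_S}\|\pi_{x,y}g\|^2\leq CS^{d+2}\sum_{b\subset\La_S}\|\pi_bg\|^2.
\]
\end{lemma}

\begin{proof}
Let $\gamma=(z_0,\dots,z_k)$ go from $x$ to $y$ by adjusting the coordinates one after another. Each bond lies on at most $CS^{d+1}$ such paths. So it suffices to prove
\begin{equation}\label{eq.path}
\|\pi_{x,y}g\|^2\leq Ck\sum_{b\in\gamma}\|\pi_bg\|^2 .
\end{equation}

We start with a crude bound. Suppose that $z_i$ is occupied and $z_j$ is empty. Move the particles between them one after another, starting with the one closest to $z_j$. The first goes to $z_j$, and each later one goes to the place left by the previous one. Each bond is used once, and each intermediate configuration differs from $\eta$ in at most four sites of the path. By finite energy,
\begin{equation}\label{eq.crude}
\|\pi_{z_i,z_j}g\|^2\leq C|j-i|^5\sum_{b\text{ between }z_i\text{ and }z_j}\|\pi_bg\|^2 .
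\end{equation}

For large $k$, choose $\Sigma\subset\gamma$ containing $x$ and $y$, with gaps bounded and larger than the range of the potential. The spins in $\Sigma$ are independent given the others. Given $\eta$, mark each $z\in\Sigma$ independently with probability $\delta/\mu(\eta(z)\mid\text{other spins})\geq\delta$. Given the marks and the unmarked spins, the marked spins are then i.i.d.\ and uniform. So exchanges of marked sites preserve the conditional law.

If the marked sites are $w_0=x,w_1,\dots,w_l=y$, the exchange of $x$ and $y$ is a product of the exchanges of $w_i$ and $w_{i+1}$, each used at most twice. Given $\eta$, the sites $x,y$ are both marked with probability at least $\delta^2$. The sites $z_i,z_j$ are consecutive marks with probability at most $Ce^{-c|j-i|}$. Therefore
\[
\|\pi_{x,y}g\|^2\leq Ck\sum_{i<j}e^{-c(j-i)}\|\pi_{z_i,z_j}g\|^2,
\]
and \eqref{eq.crude} gives \eqref{eq.path}.
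\end{proof}

\subsection{The $H^{-1}$ norm and flows}
We set
\begin{gather*}
\cE(g):=\sum_b\|\pi_bg\|^2,\qquad \cE_x(g):=\sum_{b\subset x+\La_1}\|\pi_bg\|^2,\\
\|F\|_{-1}:=\sup\{\br{F,g}:g\text{ local},\ \cE(g)\leq1\}.
\end{gather*}
The carr\'e du champ is $\Q=\sum_x\Q_x$, where
\[
\Q_x(u,u'):=\frac12\sum_zc_{x,z}\,\pi_{x,z}u\;\pi_{x,z}u',\qquad \Q_x(u):=\Q_x(u,u).
\]
By irreducibility, a nearest-neighbor exchange is a product of a bounded number of exchanges that have a positive rate in at least one direction. With finite energy, this gives
\begin{equation}\label{eq.coer}
c\,\cE(u)\leq\br{u,-\L u}=\tfrac12\E[\Q(u)]\leq C\,\cE(u).
\end{equation}

The operator $\L_0$ commutes with multiplication by any function of $\cN_1$ and of the spins outside $\La_1$. By local balance, $\L_0w$ is orthogonal to these functions. The Poincar\'e inequality in the fixed box $\La_1$ now gives
\begin{equation}\label{eq.sector}
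|\br{\L_xw,g}|\leq C\,\cE_x(w)^{1/2}\cE_x(g)^{1/2}.
\end{equation}
In particular, $\|\L w\|_{-1}\leq C\cE(w)^{1/2}$.

We will use the Kipnis--Varadhan inequality, which does not require reversibility; see \cite[Lemma~4.3]{CLO} and \cite[Lemma~2.4]{KLO}. In view of \eqref{eq.coer}, it reads
\begin{equation}\label{eq.KV}
\E\Big[\sup_{t\leq T}\Big(\int_0^tF_s(\eta_s)\d s\Big)^2\Big]\leq C\int_0^T\|F_s\|_{-1}^2\d s .
\end{equation}
We will also use the martingale CLT \cite[Chapter~VIII]{JS}. It says that a sequence of square-integrable martingales starting from $0$ converges to a Brownian motion of variance $\sigma^2$ if the predictable brackets converge in probability to $\sigma^2t$ and the Lindeberg condition holds. The latter follows if the expected sum of the fourth powers of the jumps tends to zero.

A \emph{flow} is a family $J=(J_b)_b$ of functions. We set
\[
\dv J:=\sum_b\pi_b^*J_b,\qquad\|J\|^2:=\sum_b\|J_b\|^2,
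\]
where $\pi_b^*$ is the adjoint in $L^2(\mu)$. Then $\|\dv J\|_{-1}\leq\|J\|$. We say that $J$ \emph{lives in} $\La_R$ if every $J_b$ is in $\F_R$, and $J_b=0$ unless $b\subset\La_{R-1}$. In that case $\dv J\in\F_R$, and all the masses of $\dv J$ vanish by \eqref{eq.tilt}.

Conversely, let $F\in\F_R$, and let $\mathcal B$ be a set of bonds in $\La_{R-1}$. By the Riesz theorem,
\begin{equation}\label{eq.Riesz}
\br{F,g}^2\leq\alpha^2\sum_{b\in\mathcal B}\|\pi_bg\|^2\ \text{ for all }g\in\F_R\quad\Longrightarrow\quad F=\dv J,\ \ \|J\|\leq\alpha,
\end{equation}
where $J$ lives in $\La_R$ and is supported on $\mathcal B$. By \eqref{eq.sector}, this applies to $F=\L_xw$ for local $w$.

\section{Flows and the regime of the Kipnis--Varadhan theorem}\label{sec.KV}

\subsection{Local functions as divergences}

\begin{lemma}\label{lem.step}
For every $m\geq0$ there are $C_m,c_m>0$ such that the following holds. If $F\in\F_R$ and $S\geq C_mR$, there is a flow $J$ living in $\La_S$ with $\|J\|\leq C_mS\|F\|$ and
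\[
\|F-\dv J\|\leq C_m\big((R/S)^{md/2}+e^{-c_mR}\big)\|F\|+C_m\sum_{k<m}|\m_k(F)|.
\]
\end{lemma}

\begin{proof}
We argue by induction on $m$. For $m=0$ we take $J=0$. Let $m\geq1$.

\textit{Step 1: creation of a particle.} Write $F=F_1+F_2$ with $F_2(\xi):=\mu^\xi_{\La_{2R}}(F)\in\F_{3R}$. By Lemma~\ref{lem.mix}(2),
\[
\|F_2-\m_0(F)\|\leq Ce^{-cR}\|F\|.
\]
Apply Lemma~\ref{lem.mix}(3) and the Riesz theorem for each boundary condition on $\La_{2R}$. We obtain functions $k_x=(1-\eta(x))k_x\in\F_{3R}$ such that, for all $g$,
\begin{equation}\label{eq.create}
\br{F_1,g}=\sum_{x\in\La_{2R}}\br{k_x,D_xg},\qquad\sum_x\|k_x\|^2\leq C\|F\|^2 .
\end{equation}
Let $G:=\sum_xk_x$, so that $\|G\|\leq CR^{d/2}\|F\|$. Taking $g=e^{\lambda\cN_M}$ gives
\[
\E[F_1e^{\lambda\cN_M}]=(e^\lambda-1)\E[Ge^{\lambda\cN_M}].
\]
By \eqref{eq.tilt}, $\m_k(G)$ is a linear combination of $\m_1(F_1),\dots,\m_{k+1}(F_1)$. Lemma~\ref{lem.mix}(5), applied to $F_2-\m_0(F)$, then yields
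\begin{equation}\label{eq.massG}
\sum_{k<m-1}|\m_k(G)|\leq C\sum_{k<m}|\m_k(F)|+Ce^{-cR}\|F\|.
\end{equation}

\textit{Step 2: transport to an annulus.} Let $\cA:=\La_{S-1}\setminus\La_{\lceil3S/4\rceil}$, and let $H$ be the number of empty sites in $\cA$. Put
\[
\psi(h):=h^{-1}\mathbf 1_{\{h\geq\delta|\cA|\}},\qquad I:=H\psi(H).
\]
By finite energy, the indicator $I$ vanishes with probability at most $e^{-c|\cA|}$. For $x\in\La_{2R}$, on the event $\eta(x)=0$,
\[
I\,D_xg-\psi(H)\sum_{y\in\cA}D_yg=\psi(H)\sum_{y\in\cA}(1-\eta(y))\big(g(\eta+\delta_x)-g(\eta+\delta_y)\big).
\]
The second moment of the right-hand side on this event is at most $C|\cA|^{-1}\sum_{y\in\cA}\|\pi_{x,y}g\|^2$. Define $Z:=\sum_{y\in\cA}D_y^*(\psi(H))$. Since $G$ does not depend on the sites of $\cA$, we have $\sum_y\br{G,\psi(H)D_yg}=\br{GZ,g}$. We apply \eqref{eq.create} to $Ig$ and use Lemma~\ref{lem.move}:
\[
\br{IF_1-GZ,g}^2\leq CS^2\|F\|^2\sum_{b\subset\La_{S-1}}\|\pi_bg\|^2 .
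\]
By \eqref{eq.Riesz}, $IF_1-GZ=\dv J'$, where $J'$ lives in $\La_S$ and $\|J'\|\leq CS\|F\|$.

We next bound $Z$. If $r_y$ denotes the conditional odds that $y$ is occupied, then $D_y^*W=r_y^{-1}\eta(y)W(\eta-\delta_y)-(1-\eta(y))W$. Hence
\[
Z=\psi(H+1)\sum_{y\in\cA}D_y^*1+H\big(\psi(H+1)-\psi(H)\big).
\]
The functions $D_y^*1$ are translates of one centered local function. The last term is at most $C/|\cA|$ when $I=1$, and at most $1$ otherwise. Thus $\|Z\|\leq CS^{-d/2}$.

\textit{Step 3: induction.} Apply the case $m-1$ to $G\in\F_{3R}$, with $S':=\lfloor S/4\rfloor$ in place of $S$. This gives $G=\dv J''+G'$. The function $Z$ depends only on sites outside $\La_{2S'}$. So $Z\dv J''=\dv(ZJ'')$, and
\[
F-\dv(J'+ZJ'')=F_2+(1-I)F_1+ZG'.
\]
By Lemma~\ref{lem.mix}(2),
\begin{gather*}
\|ZJ''\|\leq CS^{-d/2}S\|G\|\leq CS\|F\|,\\
\|(1-I)F_1\|\leq Ce^{-cS}\|F\|,\qquad\|ZG'\|\leq CS^{-d/2}\|G'\|.
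\end{gather*}
We conclude with the inductive bound on $\|G'\|$, the bound $\|G\|\leq CR^{d/2}\|F\|$, and \eqref{eq.massG}.
\end{proof}

\begin{proposition}\label{prop.flow}
Let $m\geq1$ and $0<s<md/2$. There are $K,C$ such that the following holds for every $F\in\F_R$ with $\deg(F)\geq m$. With $R_i:=K^iR$, there are flows $J^i$, $i\geq1$, living in $\La_{R_i}$, such that
\[
\|J^i\|\leq CR_i(R/R_i)^s\|F\|,\qquad\Big\|F-\sum_{j\leq i}\dv J^j\Big\|\leq C(R/R_i)^s\|F\| .
\]
\end{proposition}

\begin{proof}
Choose an integer $K\geq\max(2,C_m)$ with $C_m(K^{-md/2}+e^{-c_mK})\leq K^{-s}$, and set $J^1=0$. For $i\geq2$, apply Lemma~\ref{lem.step} to the current remainder, with radii $R_{i-1}\geq K$ and $R_i$. Divergences have no mass, so the remainder always has degree at least $m$. Its norm is therefore multiplied by at most $K^{-s}$ at each step.
\end{proof}

We call a flow \emph{admissible} if it can be written as $J=\sum_nJ^n$, where $J^n$ lives in $\La_n$ and $\sum_nn^{10d}\|J^n\|<\infty$.

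\begin{corollary}\label{cor.flow}
Let $F\in\F_R$.
\begin{enumerate}
\item If $\deg(F)>2/d$, then $\|F\|_{-1}\leq CR\|F\|$.
\item If $\deg(F)\geq24$, then $F=\dv J$ for an admissible flow $J$ such that $\sum_b\|J_b\|\leq CR^{1+d/2}\|F\|$.
\item If $d=1$, then $\|\tau_xF-F\|_{-1}\leq C|x|^{1/2}R^{3/2}\|F\|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $s>1$ in Proposition~\ref{prop.flow} for (1), and $s=10d+\frac32$ for (2). For (3), we may assume $x>0$. The function $\tau_1F-F$ has infinite degree; let $J$ be its flow from (2). Then $\tau_xF-F$ is the divergence of the sum of $x$ consecutive translates of $J$. By Young's inequality, this sum has norm at most $x^{1/2}\sum_b\|J_b\|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main} for $\deff>2$}
We have $\|f\|_{-1}<\infty$ by Corollary~\ref{cor.flow}, and the rest is the standard argument under a sector condition \cite{V95,KLO}. By \eqref{eq.coer}, \eqref{eq.sector} and the Lax--Milgram lemma, there are local functions $u_k$, forming a Cauchy sequence for $\cE$, with $\|f+\L u_k\|_{-1}\to0$. By \eqref{eq.KV}, $N^{-1/2}\Gamma_{Nt}(f)$ is approximated by the rescaled Dynkin martingale of $u_k$, locally uniformly in $t$.

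By Proposition~\ref{prop.flow} with $m=1$, every centered local function is an $L^2$ limit of functions of finite $H^{-1}$ norm. So its time averages tend to zero, by \eqref{eq.KV}. The rescaled bracket of the martingale therefore converges to $t\,\E[\Q(u_k)]$. Its jumps are $O(N^{-1/2})$, and the martingale CLT applies.

Letting $k\to\infty$, we obtain a Brownian motion of variance $\sigma^2(f)=2\lim_k\br{u_k,-\L u_k}$. This is comparable to $\|f\|_{-1}^2>0$. In the reversible case, $(u_k)$ is a maximizing sequence for the supremum in the theorem. \qed

\section{Correctors}\label{sec.cor}

\subsection{Closed forms}
A \emph{form} is an element $\omega$ of $L^2(\mu)^d$. We extend it to all bonds by $\omega_{\{x,x+e_i\}}:=\tau_x\omega_i$. To an admissible flow $J$ we associate the form
\[
\bar J_i:=\sum_x\tau_{-x}J_{\{x,x+e_i\}},\qquad\text{so that}\qquad\br{\bar J,\omega}=\sum_b\br{J_b,\omega_b}.
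\]
We call $\omega$ \emph{closed} if $\br{\bar J,\omega}=0$ for every admissible $J$ with $\dv J=0$. The closed forms make up a Hilbert space $\cC$.

For $\omega\in\cC$ and a local function $F$ of degree at least $24$, we set $U_\omega(F):=\br{\bar J,\omega}$, where $J$ is any admissible flow with $\dv J=F$. This functional is well defined, linear and translation invariant. By Corollary~\ref{cor.flow},
\begin{equation}\label{eq.Uomega}
|U_\omega(F)|\leq CR^{1+d/2}\|F\|\|\omega\|\qquad(F\in\F_R).
\end{equation}
The \emph{slope} of $\omega$ is the vector $\mathbf s(\omega)$ with entries $\chi^{-1}U_\omega(\eta(e_i)-\eta(0))$.

An \emph{affine function} is a formal sum
\[
v=\sum_x\big((\xi\cdot x)\be(x)+\tau_x\phi\big),
\]
where $\xi\in\R^d$ and $\phi$ is local and centered. Its gradient is the form $\nabla v:=(\pi_{0,e_i}v)_i$. Let $v^M$ be the sum restricted to $x\in\La_M$. Then $|\pi_bv^M|\leq C(1+\dist(0,b))$ uniformly in $M$. By dominated convergence,
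\[
\br{\bar J,\nabla v}=\lim_{M\to\infty}\br{\dv J,v^M}
\]
for every admissible $J$. It follows that $\nabla v$ is closed and has slope $\xi$.

\begin{proposition}\label{prop.closed}
The gradients of affine functions are dense in $\cC$.
\end{proposition}

\begin{proof}
It suffices to show that a closed form $\omega$ with zero slope and norm one is a weak limit of such gradients. Let $R$ be large.

\textit{Step 1: a potential.} By \eqref{eq.Uomega}, there is a centered $U\in\F_{5R}$ that represents $U_\omega$ on the functions of $\F_{5R}$ of degree at least $24$, with $\|U\|\leq CR^{1+d/2}$. Testing with $\pi_b^*G$ for $G\in\F_{5R}$, we get
\begin{equation}\label{eq.U}
\|U\|\leq CR^{1+d/2},\qquad\pi_bU=\E_{5R}\,\omega_b\quad\text{for }b\subset\La_{5R-1}.
\end{equation}
Since the slope is zero, $\br{U,\be(x)}$ equals a constant $\alpha$ for $x\in\La_{5R}$. Averaging over $x$ shows that $|\alpha|\leq CR$. We replace $U$ by $U-\alpha\chi^{-1}\sum_{x\in\La_{5R}}\be(x)$. Then \eqref{eq.U} still holds, and $|\br{U,\be(x)}|\leq C$ for $x\in\La_{3R}$.

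We claim that
\begin{equation}\label{eq.sub}
|\br{U,\tau_xG}|\leq Cn^{2d}R^{3/4}\|G\|\qquad(G\in\F_n,\ x\in\La_{3R}).
\end{equation}
For $n\geq R$ this follows from \eqref{eq.U}. For $n<R$, consider $G':=G-\m_0(G)-\chi^{-1}\m_1(G)\be(0)$. It has degree at least $2$, and $\|G'\|\leq Cn^d\|G\|$. The subtracted terms contribute at most $Cn^d\|G\|$. Apply Proposition~\ref{prop.flow} to $G'$ with $s=d-\frac14$, and stop at the last scale $n_i=K^in\leq R$. By \eqref{eq.U},
\[
|\br{U,\tau_xG'}|\leq C\Big(\sum_{j\leq i}n_j^{1+d/2}(n/n_j)^s+R^{1+d/2}(n/R)^s\Big)\|G'\|.
\]
Since $1+\frac d2-s\leq\frac34$, this proves \eqref{eq.sub}.

\textit{Step 2: a bounded approximation.} The increments $\E_{t+1}U-\E_tU$ are orthogonal. So we can choose $t\in[R,2R)$ such that $W:=\E_{t+1}U-\E_tU$ satisfies $\|W\|^2\leq CR^{d+1}$. Define
\[
\omega^R:=\nabla\sum_x\tau_x\phi,\qquad\phi:=|\La_t|^{-1}\E_tU .
\]
Then $\|\omega^R\|\leq|\La_t|^{-1}\sum_b\|\pi_b\E_tU\|$. For $b\subset\La_{t-1}$, the summand is at most $1$.

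There are $O(R^{d-1})$ other bonds that meet $\La_t$. For such a bond, let $B$ be the set of sites outside $\La_t$ within distance $\r$ of $b$. Let $\E^b$ be the conditional expectation given the spins in $\La_t\cup B$. It commutes with $\pi_b$, and $\E_tU=\E^bU-\E^bW$. Hence
\[
\|\pi_b\E_tU\|\leq1+C\|\E^bW\|.
\]
Since $\E_tW=0$, finite energy gives
\[
\|\E^bW\|^2\leq C\sum_{\sigma\in\{0,1\}^B}\E\big[\cov(W,\mathbf 1_{\{\eta|_B=\sigma\}}\mid\F_t)^2\big].
\]
By Lemma~\ref{lem.mix}(1), the conditional covariance matrix of all these indicators, indexed by $(b,\sigma)$, has bounded row sums. Bessel's inequality therefore gives $\sum_b\|\E^bW\|^2\leq C\|W\|^2$. So these bonds contribute at most $CR^{(d-1)/2}R^{(d+1)/2}=CR^d$ in total, and $\omega^R$ is bounded.

\textit{Step 3: the weak limit.} Let $\omega'$ be a form with local entries, and let $g:=\sum_i\pi^*_{0,e_i}\omega'_i$. Then
\[
\br{\omega^R,\omega'}=|\La_t|^{-1}\sum_x\br{U,\E_t\tau_xg}.
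\]
Unless $x$ is within a bounded distance of the boundary of $\La_t$, the summand equals $\br{\omega,\omega'}$ for $x\in\La_t$, and zero for $x\notin\La_t$. For the remaining $O(R^{d-1})$ sites, Lemma~\ref{lem.mix}(1) allows us to write $\E_t\tau_xg=\sum_n\tau_xG^n$ with $G^n\in\F_n$ and $\|G^n\|\leq Ce^{-cn}$. By \eqref{eq.sub}, each such summand is $O(R^{3/4})$. Thus $\br{\omega^R,\omega'}=\br{\omega,\omega'}+O(R^{-1/4})$, and $\omega^R$ converges weakly to $\omega$.
\end{proof}

\subsection{The diffusion matrix}\label{subsec.D}
Let $v$ be affine. By \eqref{eq.sector} and \eqref{eq.Riesz}, the local function $\L_0v$ is the divergence of a flow supported on the bonds of $\La_1$, of norm at most $C\|\nabla v\|$. By Proposition~\ref{prop.closed}, the formula
\[
\fa(\nabla v,\omega):=-U_\omega(\L_0v)
\]
extends to a bounded bilinear form on $\cC$. Using $\E[\L_0(v^M)^2]=0$ and translation invariance, we find
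\begin{equation}\label{eq.aQ}
\fa(\nabla v,\nabla v)=\frac12\sum_{\{y,z\}}\E[\tilde c_{y,z}(\pi_{y,z}v)^2]=\frac12\E[\Q_0(v)]\geq c\|\nabla v\|^2 .
\end{equation}
The last bound follows as in \eqref{eq.coer}.

By the Lax--Milgram lemma, for each $\xi$ there is a unique $\omega_\xi\in\cC$ of slope $\xi$ such that $\fa(\omega_\xi,\cdot)$ vanishes on the forms of slope zero. Hence there is a matrix $\BB$ with
\begin{equation}\label{eq.B}
\fa(\omega_\xi,\omega)=\chi\,\mathbf s(\omega)\cdot\BB\xi\qquad(\omega\in\cC).
\end{equation}
We define $\DD:=\frac12(\BB+\BB^{\mathsf T})$. It is positive definite by \eqref{eq.aQ}. In the reversible case, with $\L_0=\frac12\sum_zc_{0,z}\pi_{0,z}$, the form $\fa$ is symmetric. Then $\omega_\xi$ minimizes $\fa(\omega,\omega)$ among the forms of slope $\xi$, which is \eqref{eq.var}.

\begin{proposition}\label{prop.FD}
For every $\ep>0$ there are affine functions $v_i=\sum_x(x_i\be(x)+\tau_x\phi_i)$, an integer $n_0$, and flows $J_i^n$ living in $\La_n$ for $n\geq n_0$, such that for $1\leq i,j\leq d$
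\begin{gather}
r_i:=\L_0v_i+\sum_k\BB_{ki}(\eta(e_k)-\eta(0))=\sum_{n\geq n_0}\dv J_i^n,\label{eq.FD}\\
\|\bar J_i^{n_0}\|+\sum_{n>n_0}n^{10d}\|J_i^n\|\leq\ep,\qquad\big|\E[\Q_0(v_i,v_j)]-2\chi\DD_{ij}\big|\leq\ep.\label{eq.FDsmall}
\end{gather}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop.closed}, choose $v_i$ of slope $e_i$ with $\|\nabla v_i-\omega_{e_i}\|\leq\ep'$. The estimate on $\Q_0$ follows from \eqref{eq.aQ} and \eqref{eq.B} if $\ep'$ is small.

The function $r_i$ has infinite degree, so $r_i=\dv J$ for an admissible $J$. By \eqref{eq.B},
\[
|\br{\bar J,\omega}|=|\fa(\omega_{e_i}-\nabla v_i,\omega)|\leq C\ep'\|\omega\|\qquad(\omega\in\cC).
\]
By definition, $\cC^\perp$ is the closure of the forms associated with divergence-free admissible flows. Subtracting such a flow from $J$, we may assume that $\|\bar J\|\leq2C\ep'$. Finally, we take $n_0$ large and merge the terms of $J$ with $n\leq n_0$ into one.
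\end{proof}

\section{Critical cases}\label{sec.crit}

In this section $(d,p)$ is $(2,1)$ or $(1,2)$. We fix $\ep\in(0,1)$ and the objects of Proposition~\ref{prop.FD}, and write $v=(v_i)_i$, $r=(r_i)_i$ and $J^n=(J_i^n)_i$. Constants $C_\ep$, and the notations $O(\cdot)$ and $o(\cdot)$ as $N\to\infty$, may depend on $\ep$. Constants $C$ do not.

\subsection{Two-scale expansion}
Let $(\BB_2,\DD_2):=(\BB,\DD)$ if $d=2$, and $\BB_2=\DD_2:=\DD\,\mathrm{Id}_2$ if $d=1$. Take a smooth probability density $\varrho$ on $\R^2$, supported in $(-\frac12,\frac12)^2$, that is a function of $z\cdot\DD_2^{-1}z$. Set $\varrho_N:=N^{-1}\varrho(\cdot/\sqrt N)$ and
\[
g:=\mathsf G*(\varrho-\varrho_N),\qquad\mathsf G(z):=-\frac{\log(z\cdot\DD_2^{-1}z)}{4\pi\sqrt{\det\DD_2}} .
\]
Then $-\nabla\cdot\BB_2\nabla g=\varrho-\varrho_N$. By Newton's theorem, $g$ vanishes for $|z|\geq\sqrt N$, and $\nabla g=\nabla\mathsf G+O(N^{-1/2})$ for $1\leq|z|\leq\sqrt N$. Moreover,
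\begin{equation}\label{eq.g}
\begin{gathered}
|\nabla^kg(z)|\leq C(1+|z|)^{-k}\quad(k=1,2),\qquad\sum_{z\in\mathbb Z^2}g(z)^2\leq CN,\\
\int\nabla g\cdot\DD_2\nabla g=\frac{\log N}{4\pi\sqrt{\det\DD_2}}+O(1).
\end{gathered}
\end{equation}

We discretize $\nabla g$ so that its divergence is exact. For $z\in\mathbb Z^2$, define $a(z)\in\R^2$ by letting $(\BB_2a(z))_j$ be the average of $(\BB_2\nabla g)_j$ over the common side of the unit squares centered at $z$ and $z+e_j$. Then $|a(z)-\nabla g(z)|\leq C(1+|z|)^{-2}$. The divergence theorem gives
\begin{equation}\label{eq.diva}
\sum_{j=1}^2\big((\BB_2a)_j(z-e_j)-(\BB_2a)_j(z)\big)=\mathbf 1_{\{z=0\}}-\hat\varrho_N(z),
\end{equation}
where $\hat\varrho_N(z)$ is the integral of $\varrho_N$ over the unit square centered at $z$.

For $p=1$, we define
\[
A(x):=a(x),\qquad \bar u:=\sum_xg(x)\be(x),\qquad F_N:=\sum_x\hat\varrho_N(x)\be(x).
\]
For $p=2$, we define
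\begin{gather*}
A(x):=2\sum_ya_1(x,y)\be(y),\\
\bar u:=\sum_{x,y}g(x,y)\be(x)\be(y),\qquad F_N:=\sum_{x,y}\hat\varrho_N(x,y)\be(x)\be(y).
\end{gather*}
In both cases, the two-scale expansion is the local function
\[
u:=\bar u+\sum_x\sum_{i=1}^dA_i(x)\tau_x\phi_i .
\]
The slope $A(x)$ vanishes for $|x|>C\sqrt N$. Write $e(x):=(1+|x|)^{-1-d/2}$. By Lemma~\ref{lem.mix}(4),
\begin{equation}\label{eq.A}
\begin{gathered}
\|A(x)\|_{L^4}\leq C(1+|x|)^{-d/2},\qquad\|A(x+e_j)-A(x)\|_{L^4}\leq Ce(x),\\
\|u-\E u\|_{L^4}\leq C_\ep\sqrt N,\qquad\|F_N\|\leq CN^{-1/2}.
\end{gathered}
\end{equation}
Summation by parts and \eqref{eq.diva} give
\begin{equation}\label{eq.sbp}
\sum_x\sum_{j=1}^d(\BB A(x))_j\big(\eta(x+e_j)-\eta(x)\big)=\be(0)^p-F_N .
\end{equation}
For $p=2$, this uses the symmetry $a_2(x,y)=a_1(y,x)$.

\begin{lemma}\label{lem.grad}
For $y,z\in x+\La_1$, we have $\|\pi_{y,z}u-A(x)\cdot\pi_{y,z}v\|_{L^4}\leq C_\ep e(x)$.
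\end{lemma}

\begin{proof}
For $p=1$ this is Taylor's formula. Let $p=2$ and $\Delta:=\eta(y)-\eta(z)$. Then
\[
\pi_{y,z}\bar u=2\Delta\sum_{y'}\big(g(z,y')-g(y,y')\big)\be(y')+\Delta^2\big(g(z,z)-2g(y,z)+g(y,y)\big).
\]
By \eqref{eq.g}, the symmetry of $g$ and Lemma~\ref{lem.mix}(4), this equals $A(x)(z-y)\Delta$ up to $O(e(x))$ in $L^4$. Next,
\begin{multline*}
\pi_{y,z}(u-\bar u)=\sum_{x'}A(x')\pi_{y,z}\tau_{x'}\phi_1\\
+2\Delta\sum_{x'}\big(a_1(x',z)-a_1(x',y)\big)(\tau_{x'}\phi_1)(\eta^{y,z}).
\end{multline*}
The first sum involves only sites $x'$ near $x$. By \eqref{eq.A}, we may replace $A(x')$ by $A(x)$ there. The second sum is $O(e(x))$ in $L^4$, by Lemma~\ref{lem.mix}(4) and finite energy.
\end{proof}

\begin{lemma}\label{lem.avg}
For every local function $\gamma$, as $N\to\infty$,
\[
\frac1{\log N}\sum_xA_i(x)A_j(x)\tau_x\gamma\longrightarrow\Sigma_{ij}\,\E[\gamma]\qquad\text{in }L^1 .
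\]
Here $\Sigma_{ij}=\lim_N(\log N)^{-1}\int\partial_ig\,\partial_jg$ if $p=1$, and $\Sigma_{11}=\chi/(2\pi\DD^2)$ if $p=2$.
\end{lemma}

\begin{proof}
Suppose first that $\gamma$ is centered. By \eqref{eq.A}, replacing $\gamma$ by the average of its translates over $\La_k$ changes the sum by $O_k(1)$ in $L^1$. After this replacement, H\"older's inequality bounds its $L^1$ norm by $C_\gamma k^{-d/2}\log N$. We let $N\to\infty$ and then $k\to\infty$.

It remains to treat $\gamma=1$, which is immediate for $p=1$. For $p=2$, the decay of correlations, \eqref{eq.g} and symmetry give
\[
\E\sum_xA(x)^2=4\chi\sum_{x,y}a_1(x,y)^2+O(1)=2\chi\int|\nabla g|^2+O(1)=\frac{\chi\log N}{2\pi\DD^2}+O(1).
\]
View $a_1$ as a matrix. Since $|a_1(x,y)|\leq C(1+|x|+|y|)^{-1}$, Hilbert's inequality bounds its operator norm by a constant. By Lemma~\ref{lem.mix}(4), the variance of $\sum_xA(x)^2$ is at most
\[
C\|a_1^{\mathsf T}a_1\|_{\ell^2}^2\leq C\|a_1\|^2_{\mathrm{op}}\|a_1\|^2_{\ell^2}\leq C\log N .\qedhere
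\]
\end{proof}

\subsection{The remainder}

\begin{proposition}\label{prop.rem}
We have $f+\kappa\L u=\mathcal R_1+\mathcal R_2$, with
\[
\|\mathcal R_1\|_{-1}^2\leq C\ep^2\log N+o(\log N),\qquad\|\mathcal R_2\|\leq CN^{-1/2}.
\]
\end{proposition}

\begin{proof}
\textit{Step 1: decomposition.} We write $A(x)=A^n(x)+B^n(x)$, where $B^n:=0$ for $p=1$, and
\[
B^n(x):=2\sum_{y\in x+\La_n}\big(a_1(x,y)-a_1(x,x)\big)\be(y)\qquad\text{for }p=2.
\]
Then $A^n(x)$ is invariant under exchanges inside $x+\La_n$, and $|B^n(x)|\leq Cn^2(1+|x|)^{-2}$.

Let $w_x:=u-A^1(x)\cdot v^M$, with $M$ large. By Lemma~\ref{lem.grad}, $\cE_x(w_x)\leq C_\ep e(x)^2$. Also,
\[
\L_xu=A^1(x)\cdot\tau_x\L_0v+\L_xw_x,
\]
and all three terms vanish for $|x|>C_\ep\sqrt N$. We sum over $x$ and use \eqref{eq.FD} and \eqref{eq.sbp}:
\begin{equation}\label{eq.Lu}
\L u=F_N-\be(0)^p+\sum_x\L_xw_x+\sum_{n\geq n_0}\dv\Xi^n+\sum_x\tau_xG_x .
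\end{equation}
Here, with flows translated together with their bonds,
\[
\Xi^n:=\sum_xA^n(x)\cdot\tau_xJ^n,\qquad\tau_xG_x:=\sum_{n\geq n_0}B^n(x)\cdot\tau_x\dv J^n-B^1(x)\cdot\tau_x\L_0v .
\]
By \eqref{eq.sector}, $\|\sum_x\L_xw_x\|_{-1}^2\leq C_\ep\sum_xe(x)^2\leq C_\ep$.

\textit{Step 2: the flows.} By \eqref{eq.A}, the value of $\Xi^{n_0}$ on the bond $\{x,x+e_j\}$ equals $\sum_iA_i(x)\tau_x(\bar J_i^{n_0})_j$, up to $O(e(x))$ in $L^2$. Lemma~\ref{lem.avg} and \eqref{eq.FDsmall} give
\[
\|\Xi^{n_0}\|^2\leq C\ep^2\log N+o(\log N).
\]
For $n>n_0$ we have
\[
\|A^n(x)\cdot\tau_xJ^n\|\leq Cn(1+|x|)^{-d/2}\|J^n\|.
\]
This is clear for $p=1$. For $p=2$, we bound the terms of $A^n(x)$ with $y\in x+\La_{2n}$ pointwise, and apply Lemma~\ref{lem.mix}(2) and (4) to the others. Each bond receives contributions from at most $Cn^d$ sites $x$. Hence
\[
\sum_{n>n_0}\|\Xi^n\|\leq C\sqrt{\log N}\sum_{n>n_0}n^{1+d/2}\|J^n\|\leq C\ep\sqrt{\log N}.
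\]

If $p=1$, then $G_x=0$, and $f-\kappa\be(0)$ has degree at least $2$. Its $H^{-1}$ norm is finite by Corollary~\ref{cor.flow}(1). So the proof is complete in this case, with $\mathcal R_2=\kappa F_N$.

\textit{Step 3: the diagonal terms for $p=2$.} Since $\|\dv J^n\|\leq Cn^{1/2}\|J^n\|$, we can write $G_x=\sum_nG_x^n$ with $G_x^n\in\F_n$ and
\[
\sum_nn^7\|G_x^n\|\leq C_\ep(1+|x|)^{-2}.
\]
By Corollary~\ref{cor.flow}(3),
\[
\Big\|\sum_x(\tau_xG_x-G_x)\Big\|_{-1}\leq C_\ep\sum_x|x|^{1/2}(1+|x|)^{-2}\leq C_\ep .
\]
The part of $f+\kappa\L u-\kappa F_N$ that remains to be estimated is
\[
\Psi:=f-\kappa\be(0)^2+\kappa\sum_xG_x=\sum_n\Psi^n,\qquad\Psi^n\in\F_n,\quad\sum_nn^7\|\Psi^n\|\leq C_\ep .
\]
The function $\Psi^n-\sum_{k\leq2}\m_k(\Psi^n)h_k$ has degree at least $3$. By Lemma~\ref{lem.mix}(5) and Corollary~\ref{cor.flow}(1), its $H^{-1}$ norm is at most $Cn^3\|\Psi^n\|$. Therefore
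\[
\Big\|\Psi-\sum_{k\leq2}\alpha_kh_k\Big\|_{-1}\leq C_\ep,\qquad\text{where }\alpha_k:=\sum_n\m_k(\Psi^n).
\]

To compute $\alpha_k$, we apply $\m_k$ to \eqref{eq.Lu}. The functions $\L u$, $\L_xw_x$, $\dv\Xi^n$ and $\tau_xG_x^n-G_x^n$ have no mass. The series can be treated term by term. Indeed, for fixed $N$, truncating them at $n\leq n_1$ leaves a function in $\F_{n_1+O(\sqrt N)}$ of norm $O_N(n_1^{-9})$, whose masses of order at most $2$ tend to zero. We obtain $\alpha_k=\m_k(f-\kappa F_N)$.

By \eqref{eq.m2} and the definition of $\kappa$,
\[
|\alpha_k|\leq C\sum_{x,y}\hat\varrho_N(x,y)e^{-c|x-y|}\leq CN^{-1/2}.
\]
We take $\mathcal R_2:=\kappa F_N+\sum_{k\leq2}\alpha_kh_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main} for $\deff=2$}
Let $M_t:=u(\eta_t)-u(\eta_0)-\int_0^t\L u(\eta_s)\d s$. Then
\begin{equation}\label{eq.dec}
\Gamma_{Nt}(f)=\kappa M_{Nt}+\kappa\big(u(\eta_0)-u(\eta_{Nt})\big)+\Gamma_{Nt}(\mathcal R_1)+\Gamma_{Nt}(\mathcal R_2).
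\end{equation}
Fix $T>0$.

\textit{Step 1: the error terms.} By \eqref{eq.KV} and Proposition~\ref{prop.rem},
\[
\limsup_{N\to\infty}\frac1{N\log N}\E\Big[\sup_{t\leq T}\big(\Gamma_{Nt}(\mathcal R_1)^2+\Gamma_{Nt}(\mathcal R_2)^2\big)\Big]\leq CT\ep^2 .
\]
For the boundary term, let $w:=(u-\E u)^2$. By \eqref{eq.A} and Lemma~\ref{lem.grad}, $\|w\|^2=O(N^2)$ and
\[
\cE(w)\leq C\|u-\E u\|_{L^4}^2\sum_b\|\pi_bu\|_{L^4}^2=O(N\log N).
\]
We apply Dynkin's formula to $w$, and use \eqref{eq.sector}, \eqref{eq.KV} and Doob's inequality:
\[
\E\Big[\sup_{t\leq NT}w(\eta_t)^2\Big]\leq C\big(\|w\|^2+NT\,\cE(w)\big)=O(N^2\log N).
\]
Hence $\sup_{t\leq T}|u(\eta_{Nt})-u(\eta_0)|$ is $o(\sqrt{N\log N})$ in $L^4$.

\textit{Step 2: the martingale.} By Lemma~\ref{lem.grad} and \eqref{eq.A},
\[
\Q(u)=\sum_x\sum_{i,j}A_i(x)A_j(x)\tau_x\Q_0(v_i,v_j)+O(1)\qquad\text{in }L^1 .
\]
By Lemma~\ref{lem.avg} and stationarity, the bracket of $M_{Nt}/\sqrt{N\log N}$ converges in $L^1$ to $\sigma_\ep^2t$, where
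\[
\sigma_\ep^2:=\sum_{i,j}\Sigma_{ij}\E[\Q_0(v_i,v_j)].
\]
The expected sum of the fourth powers of its jumps on $[0,T]$ is at most
\[
\frac{C_\ep NT}{(N\log N)^2}\sum_x(1+|x|)^{-2d}\longrightarrow0 .
\]
So this martingale converges to a Brownian motion of variance $\sigma_\ep^2$.

By \eqref{eq.FDsmall}, $\sigma_\ep^2\to2\chi\sum_{i,j}\Sigma_{ij}\DD_{ij}$ as $\ep\to0$. This limit is $\chi/(2\pi\sqrt{\det\DD})$ for $p=1$, by \eqref{eq.g}, and it is $\chi^2/(\pi\DD)$ for $p=2$. We conclude by letting $N\to\infty$ and then $\ep\to0$ in \eqref{eq.dec}. \qed

\section{The case $d=1$ and $\deg(f)=1$}\label{sec.fbm}

As in \cite{GJ}, we reduce this case to the density field. The function $f-\kappa\be(0)$ has degree at least $2$, so its additive functional is negligible by the cases already proved. We may therefore take $f=\be(0)$.

\textit{Step 1: smoothing and tightness.} Let $\theta$ be a smooth compactly supported probability density with $\theta(0)>0$. For $\ell\geq1$, let $f_\ell$ be the average of the $\be(x)$ with weights proportional to $\theta(x/\ell)$. By Corollary~\ref{cor.flow}(3) and Lemma~\ref{lem.mix}(4),
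\[
\|f-f_\ell\|_{-1}^2\leq C\ell,\qquad\|f_\ell\|^2\leq C/\ell .
\]
For $t\geq1$, the choice $\ell=\sqrt t$ and \eqref{eq.KV} give $\E[\Gamma_t(f)^2]\leq Ct^{3/2}$. The same bound is trivial for $t\leq1$. Tightness follows from Kolmogorov's criterion.

Put $n:=\sqrt N$ and $Y(\varphi):=n^{-1/2}\sum_x\varphi(x/n)\be(x)$. Let $\theta_\alpha:=\alpha^{-1}\theta(\cdot/\alpha)$. The choice $\ell=\alpha n$ shows that $N^{-3/4}\Gamma_{Nt}(f)$ differs from $\int_0^tY(\theta_\alpha)(\eta_{Ns})\d s$ by at most $C\sqrt{\alpha t}+o(1)$ in $L^2$.

\textit{Step 2: two-scale expansion.} We use Proposition~\ref{prop.FD}, and write $v=v_1$, $\phi=\phi_1$ and $J=\sum_kJ_1^k$. For a Schwartz function $\varphi$, let
\[
A(x):=n^{-3/2}\varphi'(x/n),\qquad u[\varphi]:=Y(\varphi)+\sum_xA(x)\tau_x\phi .
\]
Then $\|u[\varphi]-Y(\varphi)\|=O(1/n)$. By Taylor's formula, the errors $\pi_{y,z}u[\varphi]-A(x)\pi_{y,z}v$, for $y,z\in x+\La_1$, have sup norms whose squares sum to $O(n^{-4})$. As in \eqref{eq.Lu},
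\[
\L u[\varphi]=\DD\sum_x\big(A(x)-A(x-1)\big)\be(x)+\dv\sum_xA(x)\tau_xJ+\sum_x\L_xw_x,
\]
with $\sum_x\cE_x(w_x)=O(n^{-4})$. Since $\sum_b(1+\dist(0,b))\|J_b\|<\infty$, the flow in the middle term differs from $(A(x)\tau_x\bar J)_x$ by $O(n^{-2})$ in norm. Hence $N\L u[\varphi]=\DD\,Y(\varphi'')+\mathcal R_1+\mathcal R_2$, with
\[
N^{-1}\|\mathcal R_1\|_{-1}^2\leq C\ep^2\|\varphi'\|_{L^2(\R)}^2+o(1),\qquad\|\mathcal R_2\|=o(1).
\]
Moreover, $N\Q(u[\varphi])\to\E[\Q_0(v)]\,\|\varphi'\|^2_{L^2(\R)}$ in $L^1$, by Lemma~\ref{lem.mix}(4). The jumps of $u[\varphi]$ are $O(n^{-3/2})$. All these estimates are uniform on bounded sets of Schwartz functions.

\textit{Step 3: finite-dimensional distributions.} Let $\psi$ be a step function supported in $[0,T]$, and let $\mathsf P_t:=e^{t\DD\partial_x^2}$. For $s\leq T$, define
\[
\varphi_s:=\int_s^T\psi(s')\,\mathsf P_{s'-s}\theta_\alpha\d s',
\]
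so that $\partial_s\varphi_s+\DD\varphi_s''=-\psi(s)\theta_\alpha$ and $\varphi_T=0$. Extend the stationary process to negative times, and apply Dynkin's formula to $u[\varphi_s](\eta_{Ns})$ on $[-S,T]$.

By Step 2 and \eqref{eq.KV}, the integral $\int\psi(s)Y(\theta_\alpha)(\eta_{Ns})\d s$ equals the final value of a martingale plus an error. As $N\to\infty$, the $L^2$ norm of the error is at most $C_{S,\alpha,\psi}\,\ep+C\|\varphi_{-S}\|_{L^2(\R)}+o(1)$. The bracket of the martingale has a deterministic limit, and its jumps tend to zero uniformly. So it is asymptotically Gaussian, with variance $\E[\Q_0(v)]\int_{-S}^T\|\varphi'_s\|^2_{L^2(\R)}\d s$.

Let $\ep\to0$ and then $S\to\infty$, noting that $\|\varphi_{-S}\|_{L^2(\R)}\to0$. We find that the integral converges to a centered Gaussian variable of variance
\[
2\chi\DD\int_{-\infty}^T\|\varphi_s'\|^2_{L^2(\R)}\d s=\chi\iint\psi(s)\psi(s')\br{\theta_\alpha,\mathsf P_{|s-s'|}\theta_\alpha}_{L^2(\R)}\d s\d s'.
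\]
As $\alpha\to0$, this tends to $\chi\iint\psi(s)\psi(s')(4\pi\DD|s-s'|)^{-1/2}\d s\d s'$. This is the covariance stated in Theorem~\ref{thm.main}, with $\kappa=1$. \qed

\appendix
\section{Zero current implies local balance}\label{app}

We verify (3) of Hypothesis~\ref{hyp.c} in the setting of Corollary~\ref{cor.main}(c). Let
\[
\L_0^\circ:=\frac12\sum_zc_{0,z}\pi_{0,z},\qquad w:=\frac12\sum_z\pi_{0,z}c_{0,z}.
\]
Exchanges preserve every Bernoulli measure, so $\E_\rho[\L_0^\circ u]=\E_\rho[wu]$ for all $\rho$ and all local $u$.

Expand $w=\sum_{Y\neq\emptyset}\hat w(Y)\be(Y)$, where $\be(Y):=\prod_{y\in Y}\be(y)$. The invariance of $\mu$ gives $\E[\L\be(Y)]=0$, that is, $\sum_x\hat w(Y+x)=0$ for every $Y$. Hence
\[
w=\sum_i(\tau_{e_i}q_i-q_i)
\]
for some local functions $q_i$ that are centered under $\mu$. It follows that
\[
\mathbf j_i(\rho)=\sum_xx_i\cov_\rho(w,\eta(x))=\sum_x\cov_\rho(q_i,\eta(x))=\rho(1-\rho)\frac{\mathrm d}{\mathrm d\rho}\E_\rho[q_i].
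\]
Since the current vanishes, $\E_\rho[q_i]=0$ for every $\rho$. So $q_i$ has mean zero given the number of particles in a cube containing its support. Therefore $q_i=\sum_b\pi_b^*J_{i,b}$, a finite sum with local functions $J_{i,b}$.

The operators $\mathcal K_i:=\sum_bJ_{i,b}\pi_b$ satisfy $\E[\mathcal K_iu]=\E[q_iu]$. We set
\[
\L_0:=\L_0^\circ-\sum_i\big(\tau_{e_i}\mathcal K_i\tau_{-e_i}-\mathcal K_i\big).
\]
The added terms cancel in the sum over translations, and $\E[\L_0u]=0$ for every local $u$. \qed

\end{document}
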